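# A Tight Inapproximability Exponent for the Dial-a-Ride Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Dial-a-Ride Problem (DaRP), vehicles of capacity $\lambda$ must carry $n$ riders from their origins to their destinations, without transfers, at minimum total travel distance. The problem has an $O(\sqrt\lambda\log n)$-approximation, and the factor $\sqrt\lambda$ has not been improved since 1998. We prove that its exponent is optimal. Unless $k$-Clique has a randomized fixed-parameter algorithm, no polynomial-time algorithm achieves ratio $\lambda^{1/2-\varepsilon}\,\mathrm{polylog}\,n$, even for one vehicle on a uniform metric. Under the randomized Almost-Exponential Time Hypothesis, the lower bound becomes $\sqrt\lambda/\mathrm{polylog}\,\lambda$. Earlier lower bounds were of the form $\lambda^{o(1)}$. Under either worst-case hypothesis, the same reduction shows that the exponents of the $O(\sqrt k)$-approximation for Steiner $k$-Forest and the $O(k)$-approximation for Densest $k$-Subgraph are optimal.

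## 1 Introduction

A ride-sharing service saves distance by putting riders with compatible trips into the same vehicle. Larger vehicles allow larger savings, but they also make it harder to decide who should travel together. The Dial-a-Ride Problem (DaRP) is the standard model of this decision. We are given $n$ requests in a metric space $(V,d)$ and vehicles of capacity $\lambda$, and we want the shortest routes that serve all requests. This paper determines how the best polynomial-time guarantee grows with the capacity, up to lower-order factors.

**Approximation Algorithms.** For one vehicle, the algorithm of Charikar and Raghavachari [CR98], combined with the tree embeddings of [FRT04], has ratio $O(\sqrt\lambda\log n)$. Gupta et al. [GHNR10] obtained $O(\sqrt\lambda\log^2 n)$ through an $O(\sqrt k)$-approximation for Steiner $k$-Forest. Luo, Florio, Das and Guo [LFDG22] gave an $O(\sqrt\lambda\log n)$-approximation for multiple vehicles by hierarchical grouping, and asked whether this ratio can be improved, even for one vehicle. Guarantees in terms of the number of locations have recently dropped to $|V|^{0.3+\varepsilon}$ [Chl26] and then to $\tilde O(|V|^{1/4})$ [ZX26]. The exponent of $\lambda$ has stayed at $1/2$.

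**Hardness Results.** For a long time the only lower bound was the constant inherited from the Travelling Salesman Problem. (The bound of Gørtz [Gør06] is for the variant that allows transfers.) The closest earlier work is that of Zhao and Xiao [ZX26]. Building on Manurangsi's reduction for Densest $k$-Subgraph [Man17], they excluded ratio $x^{1/(\log\log x)^c}$, for $x=\lambda$ or $x=|V|$, under the Exponential Time Hypothesis (ETH). They excluded ratio $x^{o(1)}$ under Gap-ETH. These bounds leave room for a $\lambda^{0.01}$-approximation. Moreover, both hypotheses have recently been reported to be false; see [Man26].

For Steiner $k$-Forest and Densest $k$-Subgraph, tight bounds in $k$ are known under average-case conjectures about planted subgraphs [MRS21, Chl26]. They do not transfer to DaRP. Those problems ask for one good group of requests, whereas DaRP needs a good group for almost every request.

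This leaves the following question: *Is there a polynomial-time $\lambda^{1/2-\varepsilon}\,\mathrm{polylog}\,n$-approximation for DaRP, for some $\varepsilon>0$?* We answer it negatively. Our **key contributions** are:

- We show that no such algorithm exists under the randomized form of $\mathrm{FPT}\ne\mathrm{W}[1]$ (Theorem 1). The exponent in [CR98, GHNR10, LFDG22] is therefore optimal.
- Under the randomized Almost-Exponential Time Hypothesis, we show that the factor $\sqrt\lambda$ can be improved by at most a fixed power of $\log\lambda$ (Theorem 2).
- Under either hypothesis, we obtain optimal exponents for Densest $k$-Subgraph, Smallest $k$-Edge Subgraph, Steiner $k$-Forest, edge partitioning, and the Capacitated Grouping Problem of [LFDG22] (Corollary 3).

## 2 Preliminaries

**Problem definition.** A request is an origin–destination pair in a metric space $(V,d)$. Each vehicle follows a walk from its depot. It serves a request by picking the rider up at the origin and keeping the rider on board until a later visit to the destination.

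**Definition 1 (DaRP).** Given $n$ requests, vehicles with depots, and a capacity $\lambda$, find walks of minimum total length that serve all requests, with at most $\lambda$ riders in any vehicle at any time.

Our instances come from bipartite graphs. For a bipartite graph $H$, the instance $\mathcal I(H,\lambda)$ has one location for each vertex of $H$, and one more location for the depot of a single vehicle. Any two distinct locations are at distance $1$. Each edge of $H$ is a request from its left endpoint to its right endpoint.

**Definition 2 (Partition Cost, Sparsity).** The *cost* of a set of edges is the number of vertices it touches. Let $\mathsf{part}_\lambda(H)$ be the minimum total cost of a partition of $E(H)$ into sets of at most $\lambda$ edges. The graph $H$ is *$(\lambda,D)$-sparse* if every set of $x\le\lambda$ vertices spans at most $Dx$ edges.

**Lemma 1.** *Let $H$ have $n$ edges. The optimum of $\mathcal I(H,\lambda)$ is at most $\mathsf{part}_\lambda(H)$. If $H$ is $(\lambda,D)$-sparse, the optimum is at least $n/(D+1)$.*

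*Proof.* For the upper bound, serve each part by visiting its left endpoints and then its right endpoints.

For the lower bound, a walk of length $x$ makes $x$ stops after leaving the depot. Cut them into blocks of $\lambda$ consecutive stops, the last block possibly shorter. By sparsity, at most $Dx$ requests in total are picked up and delivered within a single block. Every other request is on board during a move between two blocks. There are at most $x/\lambda$ such moves, each carrying at most $\lambda$ riders. Hence $n\le Dx+x$. ∎

Requiring the vehicle to return to its depot changes the optimum by at most $1$ and affects none of our results.

**Example 1.** Let $\lambda=q^2$. If $H$ is an edge-disjoint union of bicliques $K_{q,q}$, the optimum is at most $2n/q$. If $H$ is a forest, the optimum is at least $n/2$. We will show that a gap of almost this size is hard to detect.

**Hypotheses.** Randomized algorithms are allowed bounded two-sided error.

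- **Hypothesis A** (randomized $\mathrm{FPT}\ne\mathrm W[1]$). There is no randomized algorithm that decides whether an $N$-vertex graph has a $k$-clique in time $f(k)N^{O(1)}$, for any computable $f$.
- **Hypothesis B** (randomized form of Almost-ETH [Man26]). For every $\gamma>0$, there is no randomized algorithm for 3SAT with running time $2^{O(s^{1-\gamma})}$, where $s$ is the number of variables plus clauses.

**Standard facts.** Logarithms are binary. We use two tail bounds, which follow from Chebyshev's inequality and the union bound, respectively.

- **(T1)** A binomial variable with mean $x$ is less than $x/2$ with probability at most $4/x$.
- **(T2)** A binomial variable with mean at most $x$ is at least $j$ with probability at most $x^j/j!$.

Over a finite field $\mathbb F$ of characteristic two, a polynomial $\sum_{i<\kappa}c_iZ^{2^i}$ is called *linearized with $\kappa$ terms*. It defines an additive map on $\mathbb F$.

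**Fact 1** [LN97, Section 3.4]. *Linearized polynomials with $\kappa$ terms can take arbitrary values on any set of at most $\kappa$ points that are linearly independent over $\mathbb F_2$. If $W\subseteq\mathbb F$ is an $\mathbb F_2$-subspace of dimension $j$, then $\sigma_W(Z)=\prod_{x\in W}(Z-x)$ is linearized with $j+1$ terms.*

## 3 VES: A New Reduction for DaRP

We call the reduction *Verify, Encode and Sample* (VES). We first explain its main ideas. To realize the gap of Example 1, it must overcome two difficulties.

1. In the yes case, almost all edges must be covered efficiently by large bicliques. A reduction that hides one biclique among many other edges is useless, because the other edges dominate the cost.
2. In the no case, every small subgraph must have average degree at most $q^{\varepsilon}$. Excluding large bicliques is far from enough.

For the first difficulty, we use a proof system in which a random correct proof produces all accepted answers equally often. Feige and Kilian [FK98] used this zero-knowledge principle for another covering problem, graph coloring. Zhao and Xiao [ZX26] also select their requests using locally computable distributions of assignments. We need the following form of the principle.

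**Definition 3 (Row Verifier).** Let $1\le a<m$. An *$(m,h,a)$-row verifier* consists of a linear code $\mathcal L\subseteq\mathbb F_2^m$, a nonempty family $\mathcal T$ of $a$-element subsets of $[m]$ called *tests*, and a set $\mathrm{Acc}(I)\subseteq\mathbb F_2^{I\times h}$ of *accepted answers* for each test $I$. We require:

- **(R1)** All sets $\mathrm{Acc}(I)$ have the same nonzero size.
- **(R2)** For every test $I$ and every $i\notin I$, the projection of $\mathcal L$ to the coordinates $I\cup\{i\}$ is onto.

A matrix $X\in\mathbb F_2^{m\times h}$ is *legal* if all its columns lie in $\mathcal L$. It *passes* $I$ if its submatrix $X_I$ on the rows $I$ belongs to $\mathrm{Acc}(I)$. The verifier is *uniformly complete* if some distribution on legal matrices makes $X_I$ uniform on $\mathrm{Acc}(I)$ for every test $I$. It is *$\eta$-sound* if every legal matrix passes at most an $\eta$ fraction of the tests.

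> **Algorithm 1: Verify, Encode and Sample (VES)**
>
> **Input:** an instance of Clique or 3SAT, and an integer $q$.
>
> 1. Build a row verifier that is uniformly complete in the yes case and $1/q$-sound in the no case (Section 4).
> 2. Encode it as a set of *atoms* and a family of subsets of atoms, called *views* (Section 5).
> 3. Take a random sample of the views as left vertices, and random sets of atoms as right vertices. Join each view to the sets that contain it, obtaining $H$ (Section 6).
> 4. Return $\mathcal I(H,q^2)$.

In Step 1 for Clique, we do not try to bound the new parameters by a function of $k$. It is enough that the exponent of the running time is independent of $k$. The matrix may therefore have somewhat more than $\log N$ bits, provided that each test reads only $O(\log N)$ of them.

Steps 2 and 3 handle the second difficulty. A correct proof becomes a set of exactly $M$ atoms that contains many views. In the no case, no set of $M$ atoms contains many views. We sample the right vertices so that $M$ given atoms lie in about $q$ of them, while $M+1$ given atoms almost never lie in any. This sharp threshold produces bicliques in the yes case and sparsity in the no case. Lin [Lin18] used a threshold of this kind for $k$-Biclique.

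We obtain the following results. Both theorems hold for one vehicle on a uniform metric, and hence also for the multi-vehicle problem.

**Theorem 1.** *Assume Hypothesis A or Hypothesis B. For all constants $\varepsilon>0$ and $c\ge0$, no randomized polynomial-time algorithm approximates DaRP within $O(\lambda^{1/2-\varepsilon}\log^c n)$.*

**Theorem 2.** *Assume Hypothesis B. There is an absolute constant $c_0$ such that no randomized polynomial-time algorithm approximates DaRP within $O(\sqrt\lambda/\log^{c_0}\lambda)$.*

## 4 Part (I): Verifying

We describe both verifiers over a field $\mathbb F$ of characteristic two. The code $\mathcal L$ will be an $\mathbb F_2$-linear space of words over $\mathbb F$. Expanding each symbol in a fixed basis turns one row over $\mathbb F$ into $\log|\mathbb F|$ binary rows. Property (R2) for the rows over $\mathbb F$ implies (R2) for the binary rows.

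Both verifiers pass a random curve through the points to be checked, and test the curve at a random place. This idea comes from [BF90, ALMSS98]. Constraints that act identically on all coordinates of a vector are used in [GLRSW24]. We start with 3SAT, which is the simpler case.

**Lemma 2 (Verifier for 3SAT).** *Given a 3CNF formula of size $s$ and an integer $2\le k\le s$, one can construct a row verifier with*
$$h=\lceil s/k\rceil,\qquad m=O(k^3\log k),\qquad a=O(\log k)$$
*in time $2^{O(m+ah)}s^{O(1)}$. It is uniformly complete if the formula is satisfiable, and $1/2$-sound otherwise.*

*Proof.* Split the variables into $k$ groups of size at most $h$, so that an assignment is a list $u_1,\dots,u_k\in\{0,1\}^h$. The *type* of a clause is the triple of groups of its three literals. Split the clauses into $\tau\le k^3+k$ batches, each containing at most $h$ clauses of one type. Write $(i_1(j),i_2(j),i_3(j))$ for the type of batch $j$.

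Choose $\mathbb F$ with $20\tau\le|\mathbb F|<40\tau$. For each batch $j$ there is a polynomial map $P_j:(\mathbb F^h)^3\to\mathbb F^h$ of degree at most three that vanishes at $(u_{i_1(j)},u_{i_2(j)},u_{i_3(j)})$ exactly when the batch is satisfied. It has one coordinate per clause and is padded with zeros.

Choose distinct $\omega_1,\dots,\omega_\tau\in\mathbb F$ and put $\Psi(Z)=\prod_j(Z-\omega_j)$. Let $P(Z,\cdot)$ be the map of degree less than $\tau$ in $Z$ that equals $P_j$ at $Z=\omega_j$.

A word of $\mathcal L$ lists the values of four polynomials $\alpha_1,\alpha_2,\alpha_3,g$ at all $z\in\mathbb F\setminus\{\omega_1,\dots,\omega_\tau\}$. We require $\deg\alpha_l\le\tau+1$ and $\deg g\le3\tau+2$. We also require that there are bits $u_1,\dots,u_k$ with $\alpha_l(\omega_j)=u_{i_l(j)}$ for all $l$ and $j$. These words form an $\mathbb F_2$-linear space. A legal matrix thus comes from $\mathbb F^h$-valued polynomials and an assignment $u_1,\dots,u_k\in\{0,1\}^h$.

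The test at $z$ reads the four rows at $z$ and checks that
$$P\bigl(z,\alpha_1(z),\alpha_2(z),\alpha_3(z)\bigr)=\Psi(z)\,g(z).\tag{1}$$
Each choice of the first three rows has exactly one accepted fourth row, which gives (R1). The degree bounds let all four polynomials take arbitrary values at any two test points, with each $\alpha_l$ vanishing at every $\omega_j$. This gives (R2).

Given a satisfying assignment, choose the $\alpha_l$ uniformly subject to their values at the $\omega_j$. The left side of (1) is then a polynomial of degree at most $4\tau+2$ that is divisible by $\Psi$. Let $g$ be the quotient. Every test passes and its first three rows are uniform, so the verifier is uniformly complete.

If the formula is unsatisfiable, then for every legal matrix the two sides of (1) differ at some $\omega_j$. They therefore agree in at most $4\tau+2$ of the at least $19\tau$ tests. ∎

For Clique, adjacency is an arbitrary table, so the polynomial that describes it has large degree. The field is then too large to give each of its elements a row. We solve this by making the curves additive, so that a value at any point is a sum of a constant number of stored values. We store the quotient polynomial one coset at a time, using the decomposition along a subspace polynomial from [BS08]. An additional random curve $\mu$ masks the extra values that a coset reveals.

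**Lemma 3 (Verifier for Clique).** *There is a computable function $N_0$ with the following property. Given $k\ge2$ and a graph $G$ on $N\ge N_0(k)$ vertices, let $L=\log N$. In time $N^{O(1)}$ one can construct a power $w$ of $16$ and a row verifier with*
$$L^{1/21}\le w\le L^{1/20},\qquad w\le m=O(w\log w),\qquad ah=O(L).$$
*It is uniformly complete if $G$ has a $k$-clique, and $w^{-1/4}$-sound otherwise. The hidden constants do not depend on $k$.*

*Proof.* **Parameters.** Let $t$ be the least multiple of $4$ with $t\,2^{20t}\ge2L$. Put $w=2^t$ and $h=w^{20}$, and let $\mathbb F$ be the field with $wh=2^{21t}$ elements. Then $2L\le th=O(L)$, which gives the bounds on $w$ for large $N$. Put
$$\kappa_0=\binom k2,\qquad \kappa=\kappa_0+22,\qquad d_0=2^\kappa\sqrt w.$$
Choose $N_0(k)$ large enough that $2^{\kappa+\kappa_0+2}\le w^{1/4}$.

Fix an $\mathbb F_2$-subspace $S\subseteq\mathbb F$ of size $\sqrt w$. Since $|S|^h\ge N$, we can name the vertices of $G$ by distinct elements of $S^h$. Let $P$ be the polynomial in $2h$ variables, of degree less than $\sqrt w$ in each, that equals $0$ on pairs of adjacent vertices and $1$ on all other points of $S^h\times S^h$.

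Write $\mathbb F=W_0\oplus W_1\oplus\dots\oplus W_{21}$ over $\mathbb F_2$, with dimensions $\kappa_0,\ t-\kappa_0,\ t,\dots,t$. Let $(\omega_{ij})_{1\le i<j\le k}$ be a basis of $W_0$, and put $\Psi(Z)=\prod_{i<j}(Z-\omega_{ij})$. Let $W_*=W_2\oplus\dots\oplus W_{21}$ and $\pi=\sigma_{W_*}$. The polynomial $\pi$ has degree $h$, is constant on the cosets of $W_*$, and takes $w$ values on $\mathbb F$.

For a vector $y$ of length $h$, write $y[Z]=\sum_{j=1}^h y_jZ^{j-1}$. For a vector $g$ of $h$ polynomials of degree less than $d_0$, put
$$\hat g(Z)=g(\pi(Z))[Z].$$
The products $Z^{j-1}\pi(Z)^i$ have distinct degrees. Hence $g\mapsto\hat g$ is a bijection onto the polynomials of degree less than $hd_0$.

**The code.** A word of $\mathcal L$ lists

- $\alpha(x),\beta(x),\mu(x)$ for all nonzero $x\in W_1\cup\dots\cup W_{21}$, and
- $g(y)$ for all $y\in\pi(\mathbb F)$.

Here $\alpha,\beta,\mu$ are linearized with $\kappa$ terms, and $\deg g<d_0$. We also require that there are $u_1,\dots,u_k\in S$ with
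$$\alpha(\omega_{ij})=u_i,\qquad\beta(\omega_{ij})=u_j\qquad\text{for all }i<j.\tag{2}$$
These words form an $\mathbb F_2$-linear space, of binary length $m$ with $w\le m\le21t\cdot64w$. A legal matrix comes from $\mathbb F^h$-valued polynomials $\alpha,\beta,\mu,g$ that satisfy (2) for some $u_1,\dots,u_k\in S^h$.

**The tests.** There is one test for each $z=z_1+\dots+z_{21}$ with $z_j\in W_j\setminus\{0\}$. It reads the $63$ rows $\alpha(z_j),\beta(z_j),\mu(z_j)$ and one last row, $g(\pi(z))$. Thus $ah=64\cdot21\,th=O(L)$. Let
$$Y_z=z_1+\mathrm{span}_{\mathbb F_2}(z_2,\dots,z_{21}).$$
The test computes $\alpha(x),\beta(x),\mu(x)$ for $x\in Y_z$ by adding the appropriate rows. Note that $z\in Y_z$ and that $\pi(x)=\pi(z)$ on $Y_z$. The test accepts if, for all $x\in Y_z$,
$$P\bigl(\alpha(x),\beta(x)\bigr)=\Psi(x)\,\bigl(g(\pi(x))[x]+\mu(x)[x]\bigr).\tag{3}$$
Listing $P$, the code, and all accepted answers takes time $2^{O(m+th)}=N^{O(1)}$.

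The polynomial $\Psi$ has no zero in $Y_z$. So for any values of the first $63$ rows, (3) prescribes the values of $y[Z]$ at $2^{20}\le h$ distinct points, where $y$ is the last row. Hence every test has exactly $|\mathbb F|^{64h-2^{20}}$ accepted answers, which gives (R1).

For any further point $x\in W_j\setminus\{0,z_j\}$, the $\kappa$ points consisting of the basis of $W_0$, the points $z_1,\dots,z_{21}$, and $x$ are linearly independent. By Fact 1, $\alpha,\beta,\mu$ can take arbitrary values at $z_1,\dots,z_{21},x$ while vanishing on $W_0$. Independently, $g$ can take arbitrary values at any two points. This gives (R2).

**Uniform completeness.** Let $u_1,\dots,u_k$ be a clique. Choose $\alpha$ and $\beta$ uniformly subject to (2), and choose $\mu$ uniformly and independently. The polynomial $P(\alpha(Z),\beta(Z))$ is divisible by $\Psi$. Its degree is less than $2h\sqrt w\cdot2^{\kappa-1}=hd_0$. The degree of $\mu(Z)[Z]$ is also less than $hd_0$. So a unique $g$ makes (3) a polynomial identity, and then all tests pass.

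Fix a test $z$. By Fact 1, its first $63$ rows are jointly uniform. Let $W_z=\mathrm{span}_{\mathbb F_2}(z_1,\dots,z_{21})$, and replace $\mu$ by $\mu+y\,\sigma_{W_z}$ for an independent uniform $y\in\mathbb F^h$. This preserves the distribution of the matrix and the values of those $63$ rows. It adds $\sigma_{W_z}(Z)\,y[Z]$ to $\hat g$.

On the $h$ points of $z+W_*$, the values of $y[Z]$ are independent and uniform. Among these points, $\sigma_{W_z}$ vanishes exactly on $Y_z$. So, given the first $63$ rows, the values of $\hat g$ on $(z+W_*)\setminus Y_z$ are independent and uniform. The last row is the coefficient vector of the unique polynomial of degree less than $h$ that agrees with $\hat g$ on $z+W_*$. It is therefore uniform among the rows that the test accepts.

**Soundness.** Suppose $G$ has no $k$-clique, and take any legal matrix. Then $P(u_i,u_j)=1$ for some $i<j$. The difference of the two sides of (3) is a polynomial of degree at most $2hd_0$ that is nonzero at $\omega_{ij}$. Every passing test $z$ is a root of this polynomial. The number of tests is
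$$(w2^{-\kappa_0}-1)(w-1)^{20}\ge wh\,2^{-\kappa_0-1}.$$
So the passing fraction is at most $2^{\kappa+\kappa_0+2}/\sqrt w\le w^{-1/4}$. ∎

Repetition reduces the soundness error.

**Lemma 4 (Product).** *Given an $(m,h,a)$-row verifier, stack $C$ copies of the matrix and let a test consist of one test in each copy. The result is a $(Cm,h,Ca)$-row verifier. Uniform completeness is preserved, and $\eta$-soundness becomes $\eta^C$-soundness.*

*Proof.* The new code is a direct sum and the new accepted sets are products, so (R1) and (R2) hold. For completeness, sample the copies independently. For soundness, the passing fractions of the copies multiply. ∎

## 5 Part (II): Encoding

A row verifier is sound only against a single legal matrix. We now make it sound against an arbitrary small collection of rows and columns. We encode each row by a randomized Reed–Solomon code and open a few columns, as in the Ligero proof system [AHIV17]. The analysis uses a birthday-type count in the spirit of [Man17].

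Fix an $(m,h,a)$-row verifier. In this section and the next, $m$ exceeds a sufficiently large absolute constant. Put
$$T=4m^5,\qquad r=T/m,\qquad M=m+T,\qquad b=\lceil4h/T\rceil+m^{13},\qquad B=ah+m^{19}.$$

Let $\mathbb K$ be the field with $2^b$ elements. Fix an $\mathbb F_2$-basis of $\mathbb K$ and distinct points $\xi_1,\dots,\xi_T\in\mathbb K$. Let $\mathcal L_{\mathbb K}\subseteq\mathbb K^m$ be the $\mathbb K$-span of $\mathcal L$. A vector belongs to $\mathcal L_{\mathbb K}$ exactly when each of its $b$ bit columns belongs to $\mathcal L$. By (R2), $\mathcal L_{\mathbb K}$ projects onto $\mathbb K^{I\cup\{i\}}$ for every test $I$ and every $i\notin I$.

A polynomial over $\mathbb K$ of degree less than $T/2$ is a string of $bT/2$ bits. Its *payload* consists of the first $h$ bits of its coefficients of degrees $T/4,\dots,T/2-1$.

**Definition 4 (Atoms and Views).**

- A *row atom* is a pair $(i,f)$ with index $i\in[m]$ and $f\in\mathbb K[Z]$ of degree less than $T/2$.
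- A *column atom* is a pair $(j,v)$ with index $j\in[T]$ and $v\in\mathcal L_{\mathbb K}$. It *agrees* with $(i,f)$ if $f(\xi_j)=v_i$.
- A *query* is a pair $(I,J)$, where $I$ is a test and $J\subseteq[T]$ has size $r$.
- A *view* of $(I,J)$ is a set with one row atom for each $i\in I$ and one column atom for each $j\in J$. All its row atoms must agree with all its column atoms, and the payloads of its row atoms must form an element of $\mathrm{Acc}(I)$.

There are $\Gamma=|\mathcal T|\binom Tr$ queries. By (R1) and (R2), every query has the same number of views, namely
$$\Lambda=|\mathrm{Acc}(I)|\cdot2^{a(bT/2-h)}\cdot|\mathbb K|^{r(\dim\mathcal L-a)}\ge1.$$
We have $bT\le4h+5m^{18}$. Hence there are at most $m2^{bT/2}+T2^{bm}\le2^{4B}$ atoms. There are at most $2^{m+T+2abT}=2^{O(B)}$ views, and they can be listed in time $2^{O(B)}$.

**Lemma 5 (Honest Sets).** *If the verifier is uniformly complete, there is a distribution on sets $\mathcal P$ of $M$ atoms, called honest sets, with the following properties.*

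*(a) Each honest set contains exactly one view of every query. Each view is contained in $\mathcal P$ with probability $1/\Lambda$.*

*(b) For every view $u$ and every atom $x\notin u$, we have $\Pr[x\in\mathcal P\mid u\subseteq\mathcal P]\le2^{-b}$.*

*Proof.* Draw $X$ from the distribution in Definition 3. Choose polynomials $f=(f_1,\dots,f_m)$ whose payloads are the rows of $X$, and whose remaining bit columns are independent uniform words of $\mathcal L$. All coefficient vectors of $f$ then lie in $\mathcal L_{\mathbb K}$. Let
$$\mathcal P=\{(i,f_i):i\in[m]\}\cup\{(j,f(\xi_j)):j\in[T]\}.$$
Since $X$ passes every test, $\mathcal P$ contains exactly one view of every query.

Fix a query $(I,J)$, and let $\mathcal L_0=\{v\in\mathcal L_{\mathbb K}:v_I=0\}$. By uniform completeness and (R2), the tuple $(f_i)_{i\in I}$ is uniform among the tuples with accepted payloads. Given this tuple, the columns that agree with it at an index $j$ form a coset of $\mathcal L_0$.

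Add to $f$ any fixed polynomial of degree less than $T/4$ with coefficients in $\mathcal L_0$. This preserves both the distribution of $f$ and the tuple $(f_i)_{i\in I}$. Since $r<T/4$, such polynomials take all possible values in $\mathcal L_0$ at the points $(\xi_j)_{j\in J}$. So all choices of agreeing columns are equally likely, which proves (a).

For (b), let $u$ be a view of $(I,J)$. Add $v\prod_{j\in J}(Z-\xi_j)$ to $f$, for an independent uniform $v\in\mathcal L_0$. This preserves the distribution of $f$ conditioned on $u\subseteq\mathcal P$. By (R2), $v_i$ is uniform in $\mathbb K$ for every $i\notin I$, and in particular $|\mathcal L_0|\ge2^b$. So each row outside $I$ and each column outside $J$ takes any given value with probability at most $2^{-b}$. The remaining atoms of $\mathcal P$ are those of $u$. ∎

**Lemma 6 (Few Views).** *If the verifier is $1/q$-sound and $q\le2^m$, then every set $\mathcal S$ of at most $M$ atoms contains at most $4\Gamma/q$ views.*

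*Proof.* **Counting columns.** Consider at most $M$ column atoms that have $t\le T$ distinct indices. We bound the number of ways to choose $r$ of them with distinct indices. This number is zero if $t<r$. Otherwise, Maclaurin's inequality bounds it by
$$\binom tr\Bigl(\frac Mt\Bigr)^r=\binom Tr\Bigl(1+\frac mT\Bigr)^r\prod_{i<r}\frac{1-i/t}{1-i/T}\le e\binom Tr.\tag{4}$$
Let $\zeta=1/(8m)$. If $t\le(1-\zeta)T$, the $i$-th factor of the product is at most $1-i(1/t-1/T)\le1-i\zeta/T$. The bound then improves to
$$e\binom Tr\exp\Bigl(-\frac{\zeta r^2}{4T}\Bigr)=e^{1-m^2/8}\binom Tr.\tag{5}$$

**Decoding good rows.** Call a row atom of $\mathcal S$ *good* if the column atoms of $\mathcal S$ that agree with it have more than $(1-\zeta)T$ distinct indices. A good row atom disagrees with at most $m+\zeta T\le2\zeta T$ column atoms of $\mathcal S$.

Take any nonempty collection of at most $m$ good row atoms. For the first of them, pick one agreeing column atom of $\mathcal S$ at each index where there is one. Discard those that disagree with another member of the collection. More than $T-2m\zeta T=3T/4$ column atoms remain. They have distinct indices and agree with the entire collection.

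It follows that two good row atoms with the same index are equal, since their polynomials have degree less than $T/2$. So the good row atoms are $(i,f_i)$ for $i$ in some set $I^*\subseteq[m]$.

Now apply the same observation to all good row atoms together. At more than $T/2$ points, the vector polynomial $(f_i)_{i\in I^*}$ takes a value in the projection of $\mathcal L_{\mathbb K}$ to $I^*$. By interpolation, all its coefficient vectors lie in this projection. Extend each of them to a vector of $\mathcal L_{\mathbb K}$ and take payloads. This gives a legal matrix $X$ whose $i$-th row is the payload of $f_i$ for every $i\in I^*$. (If $I^*$ is empty, take $X=0$.)

**Counting views.** Suppose all row atoms of a view in $\mathcal S$ are good. Then $X$ passes its test, and that test determines its row atoms. By soundness and (4), there are at most $(|\mathcal T|/q)\,e\binom Tr=e\Gamma/q$ such views.

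Every other view in $\mathcal S$ has a row atom that is not good. There are at most $M^a$ choices for its row atoms. By (5), the number of these views is at most
$$M^ae^{1-m^2/8}\binom Tr\le2^{-m}\binom Tr\le\Gamma/q,$$
where we used $M^a=2^{O(m\log m)}$. The two bounds add up to less than $4\Gamma/q$. ∎

## 6 Part (III): Sampling

Let $q$ be an integer with $q_0\le q\le2^m$, where $q_0$ is a sufficiently large absolute constant. In particular, $m$ is large. Put $\theta=2^{-m^7}$. We build the bipartite graph $H$ with independent random choices.

- **Left vertices.** Keep each view with probability $q/\Gamma$. This is at most $1$, since $\Gamma\ge\binom Tr\ge2^m$.
- **Right vertices.** Create $q\theta^{-M}$ vertices. Each is labelled by a set $\varphi$ that includes every atom with probability $\theta$.
- **Edges.** Join $u$ to $\varphi$ if $u\subseteq\varphi$.

Since $\theta^{-M}\le2^{5m^{12}}$, the construction takes time $2^{O(B)}$. Rounding $q/\Gamma$ to $O(B)$ binary digits has a negligible effect on the distribution of $H$, and we ignore it.

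Every view has $a+r<M$ atoms. Put $p=\theta^{M-a-r}$. A left vertex has expected degree $q/p$, so the expected number of edges is
$$\bar n=q^2\Lambda/p.$$

**Lemma 7 (Number of Edges).** *With probability at least $1-12/q$, the graph $H$ has at least $\bar n/8$ edges.*

*Proof.* By (T1), there are at least $q\Lambda/2$ left vertices, except with probability $4/q$. Each has degree less than $q/(2p)$ with probability at most $4/q$. By Markov's inequality, at least half of them have degree at least $q/(2p)$, except with probability $8/q$. ∎

**Lemma 8 (Covering by Bicliques).** *If the verifier is uniformly complete, then*
$$\mathbb E[\mathsf{part}_{q^2}(H)]\le22\,\bar n\lceil\log q\rceil/q.$$
*Moreover, $H$ contains $K_{\lceil q/2\rceil,\lceil q/2\rceil}$ with probability at least $1-8/q$.*

*Proof.* Fix an honest set $\mathcal P$. Let $U_{\mathcal P}$ be the left vertices contained in $\mathcal P$, and let $\Phi_{\mathcal P}$ be the right vertices that contain $\mathcal P$. These two sets form a biclique. Their sizes are independent binomial variables with mean $q$, so (T1) gives the second claim.

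Cut both sides into blocks of at most $q$ vertices. This partitions the edges of the biclique into sets of at most $q^2$ edges, at expected cost at most
$$2q\cdot\mathbb E\bigl[(1+|U_{\mathcal P}|/q)(1+|\Phi_{\mathcal P}|/q)\bigr]=8q.$$

Let $\nu=\lceil\log q\rceil/p$. Draw $2\nu\Lambda$ honest sets, independently of each other and of $H$. We show that their bicliques cover almost all edges. Fix a view $u$ and a right vertex $\varphi$, and condition on $u\varphi$ being an edge. There are three ways in which this edge can remain uncovered.

1. Fewer than $\nu$ of the honest sets contain $u$. By Lemma 5(a) and (T1), this has probability at most $2/\nu\le1/q$.
2. Among the first $\nu$ honest sets that contain $u$, two share an atom outside $u$. These sets are independent samples conditioned on containing $u$. By Lemma 5(b), the probability is at most $\nu^2M2^{-b}$. This is at most $1/q$, because $\nu\le m2^{5m^{12}}$ and $b\ge m^{13}$.
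3. These $\nu$ sets are pairwise disjoint outside $u$, but $\varphi$ contains none of them. Given such sets, $\varphi$ contains each of them independently with probability $p$. So this has probability at most $(1-p)^\nu\le1/q$.

Hence at most $3\bar n/q$ edges are uncovered in expectation. Put each of them in a part of its own, at cost $2$. Keep each covered edge in only one of the parts that contain it. The expected total cost is at most
$$16q\nu\Lambda+6\bar n/q\le22\,\bar n\lceil\log q\rceil/q.\qquad∎$$

**Lemma 9 (Sparsity).** *If the verifier is $1/q$-sound, then $H$ is $(q^2,B^3)$-sparse with probability at least $0.99$.*

*Proof.* Let $\ell=4B$, so that there are at most $2^\ell$ atoms. Let $\Delta=2\ell M$. We first show that two events hold with high probability.

**(I) Any $\Delta$ left vertices together contain more than $M$ atoms.** By Lemma 6, a fixed set of $M$ atoms contains at most $4$ left vertices in expectation. By (T2), it contains at least $\Delta$ of them with probability at most $4^\Delta/\Delta!\le2^{-\Delta}$. There are at most $2^{\ell M}$ such sets. So (I) fails with probability at most $2^{-\ell M}$.

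**(II) For every set $\mathcal S$ of $x$ atoms with $1\le x\le q^2M$, fewer than $2\ell x$ right vertices contain more than $M$ atoms of $\mathcal S$.** For a fixed $\mathcal S$, the expected number of such right vertices is at most
$$q\theta^{-M}(x\theta)^{M+1}=q\,x^{M+1}\theta\le2^{O(m^6)-m^7}\le1/2.$$
By (T2), this $\mathcal S$ violates (II) with probability at most $2^{-2\ell x}$. So (II) fails with probability at most $\sum_{x\ge1}2^{-\ell x}\le2^{1-\ell}$.

Assume both events hold. Let $U'$ be a set of at most $q^2$ left vertices. The union of its views has at most $M|U'|$ atoms. By (I), a right vertex with at least $\Delta$ neighbors in $U'$ contains more than $M$ atoms of this union. By (II), therefore,
$$\#\{\varphi:\varphi\text{ has at least }\Delta\text{ neighbors in }U'\}\le\Delta|U'|.\tag{6}$$

Now take sets $U$ of left vertices and $\Phi$ of right vertices with $|U|+|\Phi|\le q^2$. For $i\ge1$, let $n_i$ be the number of right vertices with at least $2^i\Delta$ neighbors in $U$. Form $U'$ by keeping each vertex of $U$ independently with probability $2^{1-i}$. By (T1), each of these $n_i$ vertices has at least $\Delta$ neighbors in $U'$ with probability at least $1/2$. Taking expectations in (6) gives
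$$n_i\le4\Delta|U|/2^i.$$
Also $n_i=0$ for $i>2m$, because $|U|\le2^{2m}$. So the number of edges between $U$ and $\Phi$ is at most
$$2\Delta|\Phi|+\sum_{i=1}^{2m}2^{i+1}\Delta\,n_i\le16m\Delta^2\,(|U|+|\Phi|).$$
Finally, $16m\Delta^2=O(m^{11}B^2)\le B^3$, since $B\ge m^{19}$ and $m$ is large. ∎

We can now summarize Parts (II) and (III).

**Proposition 10.** *Given an $(m,h,a)$-row verifier and an integer $q$ with $q_0\le q\le2^m$, let $B=ah+m^{19}$. A randomized algorithm running in time $2^{O(B)}$ outputs a bipartite graph $H$. With probability at least $0.9$, this graph has $n\ge q^2$ edges and satisfies the following.*

1. *If the verifier is uniformly complete, then $\mathsf{part}_{q^2}(H)=O(n\log q/q)$ and $H$ contains $K_{\lceil q/2\rceil,\lceil q/2\rceil}$.*
2. *If the verifier is $1/q$-sound, then $H$ is $(q^2,B^3)$-sparse.*

*Proof.* Lemma 7 gives $n\ge\bar n/8\ge q^2$. The first statement follows from Lemma 8 and Markov's inequality, applied with failure probability $0.05$. The second is Lemma 9. For large $q_0$, the failure probabilities add up to less than $0.1$. ∎

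## 7 Proof of Theorems 1 and 2

Set $\lambda=q^2$. By Lemma 1 and Proposition 10, with probability at least $0.9$ the optimum of $\mathcal I(H,\lambda)$ is
$$O\Bigl(\frac{n\log q}{q}\Bigr)\ \text{ in the yes case},\qquad\text{at least }\frac n{B^3+1}\ \text{ in the no case}.\tag{7}$$
By repetition, we may assume that a randomized approximation algorithm meets its guarantee with probability at least $0.9$. Run it, and answer yes if its solution costs less than $n/(B^3+1)$. This takes time $2^{O(B)}$. On large instances, the answer is correct with probability at least $0.8$ whenever the approximation ratio is
$$o\Bigl(\frac{q}{B^3\log q}\Bigr).\tag{8}$$
It remains to choose the parameters.

*Proof of Theorem 2.* Given a formula of size $s$, put $k=\lceil s^{1/100}\rceil$, $C=\lceil\sqrt k\rceil$ and $q=2^C$. Take the $C$-fold product of the verifier of Lemma 2. It is uniformly complete in the yes case and $1/q$-sound in the no case. Its parameters satisfy
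$$C\le m=O(k^{3.5}\log k),\qquad ah=O(s^{0.995}\log s).$$
Hence $q\le2^m$ and $B=O(s^{0.996})$. For large $s$ we have $B\le s\le(\log\lambda)^{200}$. So a ratio of $O(\sqrt\lambda/\log^{602}\lambda)$ satisfies (8). This decides 3SAT in randomized time $2^{O(s^{0.996})}$, contradicting Hypothesis B. ∎

*Proof of Theorem 1.* Since $\log n=O(B)$, the assumed ratio is $O(q^{1-2\varepsilon}B^c)$. Since $\log q\le B$, condition (8) holds provided that
$$q^{2\varepsilon}\ge B^{c+5}.\tag{9}$$
In the proof of Theorem 2, $q$ eventually exceeds every fixed power of $B$. This proves the theorem under Hypothesis B.

For Hypothesis A, fix the constant $C=\lceil42(c+6)/\varepsilon\rceil$, and let $(G,k)$ be a Clique instance with $N$ vertices. If $N<N_0(k)$, or if $N$ is below a suitable constant, use exhaustive search. This takes time bounded by a computable function of $k$.

Otherwise, take the $C$-fold product of the verifier of Lemma 3, and put $q=w^{C/4}$. The product is uniformly complete in the yes case and $1/q$-sound in the no case. It has $m\ge Cw$ rows, so $q\le2^m$. With $L=\log N$, we have
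$$B=ah+m^{19}=O(L)+O\bigl((L^{1/20}\log L)^{19}\bigr)=O(L).$$
The hidden constants depend on $C$ but not on $k$. Moreover, $q\ge L^{C/84}$, so $q^{2\varepsilon}\ge L^{c+6}$ and (9) holds. We thus decide the instance in time $2^{O(B)}=N^{O(1)}$, with an exponent independent of $k$. This contradicts Hypothesis A. ∎

The same graphs settle the exponents of several related problems. *Densest $k$-Subgraph* asks for $k$ vertices that span the most edges. *Smallest $k$-Edge Subgraph* asks for the fewest vertices that span at least $k$ edges. *Steiner $k$-Forest* asks for a cheapest forest that connects at least $k$ of the given terminal pairs. *Edge partitioning* [GHLO03] asks for a partition attaining $\mathsf{part}_\lambda$. *Capacitated Grouping* [LFDG22] asks for walks of minimum total length, with arbitrary starting points, that serve all requests and serve at most $\lambda$ requests each.

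**Corollary 3.** *Assume Hypothesis A or Hypothesis B, and let $\varepsilon>0$. No randomized polynomial-time algorithm approximates*

1. *Densest $k$-Subgraph within $O(k^{1-\varepsilon})$;*
2. *Smallest $k$-Edge Subgraph or Steiner $k$-Forest within $O(k^{1/2-\varepsilon})$;*
3. *edge partitioning or Capacitated Grouping within $O(\lambda^{1/2-\varepsilon})$.*

*Proof.* As in the proof of Theorem 1, we can make $q$ larger than any fixed power of $B$. It therefore suffices to exhibit a gap of $\Omega(q/B^4)$, with $k=\Theta(q)$ in the first case and $k=\Theta(q^2)$ or $\lambda=q^2$ in the others. We apply Proposition 10.

For the first statement, take $k=2\lceil q/2\rceil$. The optimum is at least $k^2/4$ in the yes case and at most $B^3k$ in the no case.

For the second, take $k=\lceil q/2\rceil^2$. Spanning $k$ edges takes at most $q+1$ vertices in the yes case and at least $k/B^3$ in the no case. This is also an instance of Steiner $k$-Forest, on a unit-length star with leaves $V(H)$ and terminal pairs $E(H)$.

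For the third, take $\lambda=q^2$. In the no case, every set of $j\le\lambda$ edges touches at least $j/B^3$ vertices, so $\mathsf{part}_\lambda(H)\ge n/B^3$. In the yes case, $\mathsf{part}_\lambda(H)=O(n\log q/q)$. Finally, a shortest walk serving a group of requests in $\mathcal I(H,\lambda)$ has length one less than the number of vertices the group touches. So the grouping optimum is within a factor of two of $\mathsf{part}_\lambda(H)$. ∎

## 8 Discussion

We have shown that, under either of two worst-case hypotheses, $1/2$ is the smallest exponent $\delta$ for which DaRP has a polynomial-time $\lambda^\delta\,\mathrm{polylog}\,n$-approximation. The hard instances have one vehicle and a uniform metric. The factor $\sqrt\lambda$ therefore comes from choosing which riders travel together.

Our bounds concern the dependence on the capacity. In the instances built from Clique, $\lambda$ is a large power of $\log n$. In those built from 3SAT, it is $2^{(\log n)^{\Omega(1)}}$. We do not prove a lower bound that is polynomial in $n$ or $|V|$, and the optimal exponent of $|V|$ remains open.

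It also remains open whether the lower bound follows from $\mathrm P\ne\mathrm{NP}$. That would need a different construction. Our two cases can be told apart in quasi-polynomial time, by searching for a biclique with $2B^3+1$ vertices on each side.
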